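\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\wG}{\widehat{G}}
\newcommand{\wW}{\widehat{W}}
\newcommand{\red}{/\!\!/}
\newcommand{\QS}{\mathcal{Q}^{\mathrm{spin}}}
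\newcommand{\QSf}{\widehat{\mathcal{Q}}^{\mathrm{spin}}}
\newcommand{\spinc}{\ensuremath{\mathrm{spin}^c}}
\newcommand{\Spinc}{\ensuremath{\mathrm{Spin}^c}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Par}{Par}

\begin{document}

\title{Kirillov's orbit method: Whittaker reduction of discrete series representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi'$ be a discrete series representation of a real semisimple Lie group, and let $G$ be a semisimple or compact subgroup that centralizes an $\mathfrak{sl}_2$-triple. The triple attaches to $\pi'$ a generalized Whittaker module, which is a unitary representation of $G$. We prove that this module is admissible exactly when the moment map is proper on the intersection of the coadjoint orbit of $\pi'$ with the Slodowy slice. Its multiplicities are then the \spinc\ quantizations of the reduced spaces. The case of the zero triple is Paradan's theorem on admissible restrictions.
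\end{abstract}

{\small\tableofcontents}

\section{Introduction}

According to the orbit method, the branching laws of a representation attached to a coadjoint orbit are encoded in the symplectic reductions of that orbit. We study this principle for the discrete series of a connected real semisimple Lie group $G'$ with finite center. Our subgroups are the semidirect products $G\ltimes U$, with $U$ unipotent, that define generalized Whittaker models. Bessel and Fourier--Jacobi models are special cases.

We use Harish-Chandra's parametrization as in \cite{Par19}. Thus $\wG_d$ is the set of regular admissible elliptic coadjoint orbits of $G$, and $\pi^G_\Ocal$ is the discrete series representation attached to $\Ocal\in\wG_d$. We fix $\Ocal'\in\wG'_d$ and write $\pi'=\pi^{G'}_{\Ocal'}$. A unitary representation is called admissible if it is a Hilbert sum of irreducible ones with finite multiplicities. The earlier results closest to ours are the following.

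\medskip

1. \emph{Compact subgroups.} When $G'$ is compact, the principle is a case of ``quantization commutes with reduction'' \cite{GS,Mei}. Paradan \cite{Par03} established it for the restriction of $\pi'$ to a maximal compact subgroup. Duflo and Vergne \cite{DV} treated compact subgroups with proper moment map, by means of character formulas. Tempered representations are considered in \cite{DV,HSY}.

2. \emph{Semisimple subgroups.} If $\pi'|_G$ is admissible, Paradan \cite[Theorem 1.2]{Par19} proved that
\begin{equation}\label{eq:paradan}
\pi'|_G=\sum_{\Ocal\in\wG_d}\QS(\Ocal'\red\Ocal)\,\pi^G_\Ocal ,
\end{equation}
where $\QS$ is the index of a \spinc\ Dirac operator on the reduced space. Admissibility amounts to the properness of the moment map, by a result of Duflo and Vargas (see \cite[Theorem 2.10]{Par19}).

3. \emph{Whittaker models.} Over $p$-adic fields, M\oe glin and Waldspurger \cite{MW} computed their dimension at the maximal orbits of the wave front set. For real groups, their existence and dimension are studied in \cite{Mat,Yam,Wal,GGS,JLLMZ}. Harris \cite{Har}, following Barbasch and Vogan \cite{BV}, expressed the wave front cycle of $\pi'$ through the volumes of the compact intersections of $\Ocal'$ with Slodowy slices.

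\medskip

We extend (\ref{eq:paradan}) to every nilpotent orbit. Identify $\g'$ with its dual by the Killing form $\langle\,,\rangle$. Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g'$, possibly zero, and let $\g'_j$ be the eigenspaces of $\ad h$, so that $f\in\g'_{-2}$. Put
$$
\uu=\g'_{\geq1},\qquad \n=\g'_{\geq 2},\qquad U=\exp\uu,\qquad N=\exp\n,\qquad \psi(\exp X)=e^{i\langle f,X\rangle}.
$$
Let $\varpi$ be the irreducible unitary representation of $U$ on which $N$ acts by the character $\psi$. Let $G\subset G'$ be a closed connected subgroup, semisimple or compact, that centralizes the triple. We replace $G$ by its connected cover, of degree at most two, on which the Weil representation extends $\varpi$ to $G\ltimes U$. Let $K$ be a maximal compact subgroup of $G$.

On the smooth vectors of $\pi'$ we have the non-negative Hermitian form
$$
B(v,w)=\int_N\psi(n)^{-1}(\pi'(n)v,w)\,dn
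$$
(see Section \ref{sec:module}). Its separated completion is a unitary representation of $G\ltimes U$ of the form $\varpi\otimes W$. We call the unitary representation $W$ of $G$ the \emph{Whittaker module} of $\pi'$. Its geometric counterpart is
$$
M=\Ocal'\cap S,\qquad\text{where } S=f+(\g')^e \text{ is the Slodowy slice.}
$$
This is a \spinc-prequantized Hamiltonian $G$-manifold, whose moment map $\Phi_G$ is the projection to $\g^*$. We put $M\red\Ocal=\Phi_G^{-1}(\Ocal)/G$. This space is also the reduction of $\Ocal'$ at the coadjoint orbit of $G\ltimes U$ defined by $\Ocal$ and $f$.

Let $\As(\Ocal')$ be the asymptotic cone of $\Ocal'$. Admissibility has the following geometric description.

\begin{theo}\label{theo:adm}
The following conditions are equivalent.
\begin{enumerate}
\item The representation $W$ of $G$ is admissible.
\item The moment map $\Phi_G:M\to\g^*$ is proper.
\item $\As(\Ocal')\cap S\cap\kk^\perp\subset\{f\}$.
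\end{enumerate}
\end{theo}

Under these conditions the reduced spaces are compact, and the integers $\QS(M\red\Ocal)$ are defined as in \cite{Par19}. Our main result is the following.

\begin{theo}\label{theo:main}
If $W$ is admissible, then it is the Hilbert sum
\begin{equation}\label{eq:main}
W=\sum_{\Ocal\in\wG_d}\QS(M\red\Ocal)\,\pi^G_\Ocal .
\end{equation}
Moreover, for every $\Ocal\in\wG_d$, the space of continuous $G\ltimes U$-maps from the smooth vectors of $\pi'$ to $\varpi\otimes\pi^G_\Ocal$ has dimension $\QS(M\red\Ocal)$.
\end{theo}

For the zero triple we have $W=\pi'|_G$ and $M=\Ocal'$, and (\ref{eq:main}) is (\ref{eq:paradan}). For any other triple, $\pi'|_G$ is never admissible, because a non-compact simple subgroup of $G'$ acts without fixed vectors on its multiplicity spaces. So (\ref{eq:paradan}) says nothing about these subgroups. For trivial $G$ and compact $M$, formula (\ref{eq:main}) gives the volume of $M$, as \cite{MW,Har} lead one to expect. Our concern is mainly with non-compact $M$, where $W$ has infinite dimension. Two families of examples are given in Section \ref{sec:adm}.

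Theorem \ref{theo:main} also gives branching laws with continuous spectrum for non-reductive subgroups. The next statement covers the Jacobi groups, for which $\dim\g'_2=1$.

\begin{coro}\label{coro:jacobi}
Suppose that $f\neq0$, that $\g'_j=0$ for $j>2$, and that $G$ centralizes $\g'_2$. Almost every $\xi\in\g'_{-2}$ belongs to a triple $(e_\xi,h,\xi)$; let $\varpi_\xi$ and $M_\xi$ be the corresponding objects. If the moment map is proper on almost every $M_\xi$, then
$$
\pi'|_{G\ltimes U}\simeq\int^\oplus_{\g'_{-2}}\ \sum_{\Ocal\in\wG_d}\QS(M_\xi\red\Ocal)\ \varpi_\xi\otimes\pi^G_\Ocal\ d\xi .
$$
\end{coro}

It is natural to ask whether the multiplicity formula holds, without admissibility of $W$, at every $\Ocal$ for which $M\red\Ocal$ is compact. We do not prove this.

The proof contracts $G'$ to a Heisenberg group at the point $f$. In the limit, $\pi'$ becomes an oscillator representation tensored with $W$, and $\Ocal'$ becomes the product of $M$ with a symplectic vector space. The local character formulas for $\pi'$ then give the $K$-character of $W$.

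Several ideas are borrowed. The dilation of test functions comes from \cite{MW}, and the use of microlocalized vectors from Nelson and Venkatesh \cite{NV}. The tensor decomposition is an analytic counterpart of Losev's decomposition of the enveloping algebra \cite{Los}. Regularized unipotent integrals of matrix coefficients appear in \cite{LM,BP}. The passage from characters to quantization is in the spirit of \cite{DV}, and the passage from $K$ to $G$ is that of \cite{Par19}.

\section{Whittaker reduction}

We write $gx$ for $\Ad(g)x$, and we fix a $K$-invariant Euclidean norm on $\g'$. We put $\omega_x(Y,Y')=\langle x,[Y,Y']\rangle$ and $a_r=\exp((\log r)h)$.

\subsection{Slodowy slices}\label{sec:slices}

Let $\vv=[e,\g']$. It is a complement of the kernel $(\g')^f$ of $\omega_f$, and its orthogonal for the Killing form is $(\g')^e\subset\g'_{\geq0}$. We have $\vv=\n\oplus\g'_1\oplus\vv_{\leq0}$. For $\omega_f$, the space $\g'_1$ is symplectic, while $\n$ and $\vv_{\leq0}$ are isotropic and in duality. The maps $\delta_\eps=\eps^2\Ad(a_\eps)$ contract $S$ to $f$:
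$$
\delta_\eps\Big(f+\sum_{j\geq0}z_j\Big)=f+\sum_{j\geq 0}\eps^{j+2}z_j,\qquad z_j\in(\g')^e\cap\g'_j .
$$
We use the following standard facts \cite{GG,BV}.
\begin{itemize}
\item For $x\in S$, the form $\omega_x|_\vv$ is non-degenerate, and $\g'=(\g')^e\oplus[\vv,x]$.
\item The action map $U\times S\to f+\n^\perp$ is a diffeomorphism.
\item $G'f\cap S=\{f\}$.
\end{itemize}
So $M$ is a symplectic submanifold of $\Ocal'$, and the symplectic orthogonal of $T_mM$ is $[\vv,m]$. The second fact gives the description of $M\red\Ocal$ as a reduction of $\Ocal'$. Since the stabilizers of $G'$ on $\Ocal'$ are compact tori, the action of $G$ on $M$ is proper and has abelian infinitesimal stabilizers.

The manifold $M$ is closed and semialgebraic in $\g'$, and so are the fixed point sets $M^s$, $s\in K$. They have finitely many components and polynomial volume growth. A continuous semialgebraic function on a closed semialgebraic set is polynomially bounded \cite{BCR}. In particular, if the moment map $\Phi_K:M\to\kk^*$ is proper, there are constants $C,A$ such that
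\begin{equation}\label{eq:growth}
|m|\leq C(1+|\Phi_K(m)|)^A,\qquad m\in M.
\end{equation}

\subsection{The Whittaker module}\label{sec:module}

Let $\pi$ be any unitary representation of $G'$, with Sobolev norms $\|\cdot\|_a$ on its space $\pi^\infty$ of smooth vectors. Put $Q=\sum_{j\geq2}j\dim\g'_j$.

\begin{lem}\label{lem:shell}
Let $\Sigma\subset N\setminus\{1\}$ be compact. For $\chi$ smooth and supported in $\Sigma$, $r\geq1$, $0<\hbar\leq1$ and $p\in\mathbb{N}$, we have
\begin{multline*}
\Big|\int_N\chi(a_r^{-1}na_r)\,e^{-i\langle f,\log n\rangle/\hbar}(\pi(n)v,w)\,dn\Big|\\
\leq C_p\,r^{Q-p}\,\hbar^p\sum_{a+b+c\leq p}r^{-c}\,\|\chi\|_{C^c}\|v\|_a\|w\|_b .
\end{multline*}
\end{lem}

\begin{proof}
Put $T(\chi)=\int_N\chi(n)e^{-i\langle f,\log n\rangle/\hbar}\pi(n)\,dn$. Choose bases $(Y_j)$ of $\g'_{\leq1}$ and $(X_l)$ of $\n$, and write $n^{-1}Y_j=\sum_k u_{jk}(n)Y_k+\sum_l u'_{jl}(n)X_l$. We move $d\pi(Y_j)$ across $\pi(n)$ and integrate by parts in the directions $X_l$. This gives
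$$
\frac{i}{\hbar}\,T(\ell_j\chi)=d\pi(Y_j)T(\chi)-\sum_kT(u_{jk}\chi)\,d\pi(Y_k)+\sum_lT\big(X_l(u'_{jl}\chi)\big),
$$
where $\ell_j(n)=\langle nf-f,Y_j\rangle$. For $n\neq1$, the element $nf-f$ is a non-zero element of $\g'_{\geq0}$. So the functions $\ell_j$ have no common zero on $\Sigma$.

Apply the identity to $\ell_j\chi/\sum_k\ell_k^2$, sum over $j$, and iterate $p$ times. We obtain the lemma for $r=1$, with only derivatives along $\g'_{\leq1}$ falling on $v$ and $w$. For general $r$, conjugate by $a_r$. This replaces $\hbar$ by $\hbar/r^2$, multiplies $dn$ by $r^Q$, and multiplies each of these derivatives by at most $r$.
\end{proof}

\begin{defi}
For $v,w\in\pi^\infty$ and $\chi_0\in C_c^\infty(N)$ with $\chi_0(1)=1$, we put
$$
B(v,w)=\lim_{r\to\infty}\int_N\chi_0(a_r^{-1}na_r)\,\psi(n)^{-1}(\pi(n)v,w)\,dn .
$$
\end{defi}

Decompose $N$ into a ball and shells of radii $2^k$, by a smooth partition of unity adapted to the dilations $a_r$. By Lemma \ref{lem:shell} and dominated convergence, the limit is the sum of the integrals over these pieces. So it is independent of $\chi_0$ and continuous on $\pi^\infty$.

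The same argument allows us to translate the cut-off by an element of $N$, or to conjugate it by an element of $G\ltimes U$. Hence $B$ is $G\ltimes U$-invariant and $B(\pi(n)v,w)=\psi(n)B(v,w)$. Taking $\chi_0$ of positive type, we see that $B$ is non-negative.

Let $q:\pi^\infty\to\wW$ be the separated completion for $B$. By the Stone--von Neumann theorem, $\wW=\varpi\otimes W$ for a unitary representation $W$ of $G$.

\begin{lem}\label{lem:tempered}
For $\pi=\pi'$, the module $W$ is contained in a multiple of $L^2(G)$.
\end{lem}

\begin{proof}
An inclusion $\pi'\subset L^2(G')$ induces an isometric inclusion of the completions. For the left regular representation, $C_c^\infty(G')$ is dense in the smooth vectors, and the completion is $L^2(N\backslash G',\psi)$. As a representation of $G\ltimes U$, this space is contained in a multiple of $\Ind_N^{G\ltimes U}\psi$. By induction in stages, the latter is a multiple of $\varpi\otimes L^2(G)$.
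\end{proof}

Choose a $K$-invariant compatible complex structure on $\g'_1$. The projection of $\varpi$ onto its vacuum line $\mathbb{C}\mathbf{1}$ is the integral of $\varpi(\exp Y)$, $Y\in\g'_1$, against a $K$-invariant Gaussian. We denote this integral by $E$, in any representation. For $\tau\in\widehat K$, let $P_\tau$ be the isotypic projection. The spaces $EP_\tau\wW$ are the $K$-isotypic components of $\mathbf 1\otimes W$.

\section{Contraction to a Heisenberg group}

In this section $\pi$ is still any unitary representation of $G'$.

\subsection{Localized vectors}

For $x,Y\in\g'$ and $0<\eps\leq1$, put
$$
\pi^x_\eps(Y)=e^{-i\langle x,Y\rangle/\eps}\,\pi(\exp\eps Y),\qquad D^x_Y=\eps\,d\pi(Y)-i\langle x,Y\rangle/\eps .
$$
Let $\|\cdot\|_{p,x}$ be the Sobolev norm of order $p$ built from the operators $D^x_Y$. It depends on $\eps$. We have
\begin{equation}\label{eq:conj}
\pi(g)^{-1}D^y_Y\,\pi(g)=D^x_{g^{-1}Y}+i\langle gx-y,Y\rangle/\eps .
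\end{equation}
The Campbell--Hausdorff formula gives
\begin{equation}\label{eq:bch}
\pi^x_\eps(Y)\,\pi^x_\eps(Y')=e^{\frac i2\omega_x(Y,Y')+O(\eps)}\,\pi^x_\eps(Y+Y'+O(\eps)),
\end{equation}
where the remainders are analytic in $(\eps,Y,Y')$.

Fix a sequence $\eps\to0$ and a free ultrafilter on it, along which all limits of vectors and their scalar products are taken. Let $K_x$ be the stabilizer of $x$ in $K$. Let $\Vcal^x$ be the space of families $v=(v_\eps)$ of smooth vectors that stay bounded under every monomial in the operators $D^x_Y$, $Y\in\g'$, and $d\pi(Z)$, $Z\in\kk_x$. Let $\Hcal^x$ be its separated completion for $\lim(v_\eps,w_\eps)$.

By (\ref{eq:conj}), the group $K_x$ and the operators $\pi^x_\eps(Y)$ preserve $\Vcal^x$. So does integration against a Gaussian on $\g'_1$. The matrix coefficients of elements of $\Vcal^x$ are equicontinuous, so their limits are locally uniform. By (\ref{eq:bch}), we obtain on $\Hcal^x$ a continuous unitary representation $\pi_0$ of the semidirect product of $K_x$ with the Heisenberg group of $(\g',\omega_x)$:
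$$
\pi_0(Y)\pi_0(Y')=e^{\frac i2\omega_x(Y,Y')}\pi_0(Y+Y').
$$

\begin{lem}\label{lem:eval}
Let $\ii\subset\g'$ be isotropic for $\omega_x$ and meet its kernel trivially. Write $\Hcal^x=L^2(\ii^*;\mathcal R)$, with $\ii$ acting by multiplication. For a suitable Lebesgue measure,
$$
\int_\ii(\pi_0(Y)v,w)\,dY=(v(0),w(0))_{\mathcal R},\qquad v,w\in\Vcal^x,
$$
and the vectors $v(0)$ are dense in $\mathcal R$.
\end{lem}

\begin{proof}
The model is given by the Stone--von Neumann theorem. Elements of $\Vcal^x$ are smooth vectors, hence Schwartz functions, and the formula is Fourier inversion. Since $\Vcal^x$ is dense and stable under the translations of $\ii^*$, a vector orthogonal to all the $v(0)$ is zero.
\end{proof}

Now let $x\in S$. It agrees with $f$ on $\uu$, so for $Y\in\uu$ the operator $\pi_\eps(Y)=\pi_\eps^x(Y)$ does not depend on $x$. We put
$$
q_\eps=c_\eps\,q\circ\pi(a_\eps)^{-1},\qquad c_\eps^2=\eps^{Q-\dim\n},\qquad B_\eps(v,w)=(q_\eps v,q_\eps w).
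$$
A change of variables shows that $B_\eps(v,w)$ is the regularized integral $\int_\n(\pi_\eps(X)v,w)\,dX$. The map $q_\eps$ commutes with $K$. It is invariant under $\pi_\eps(X)$ for $X\in\n$, and for $Y\in\g'_1$ it intertwines $\pi_\eps(Y)$ with the action of $\exp Y$ on $\wW$.

\begin{lem}\label{lem:local}
Let $x,y$ vary in a bounded subset of $S$. For every $p$ there are $p'$ and $C$ such that, for $0\leq R\leq1/\eps$,
$$
\Big|B_\eps(v,w)-\int_{|X|\leq R}(\pi_\eps(X)v,w)\,dX\Big|\leq C\,\Big(1+R+\frac{|x-y|}{\eps}\Big)^{-p}\|v\|_{p',x}\|w\|_{p',y}.
$$
\end{lem}

\begin{proof}
Let $\|g\|$ be the operator norm of $\Ad(g^{-1})$. In (\ref{eq:conj}), take for $Y$ a unit vector with $|\langle gx-y,Y\rangle|\geq c\,|gx-y|$. The two operators differ by a scalar, so the binomial formula gives
\begin{equation}\label{eq:pointwise}
|(\pi(g)v,w)|\leq C_p\Big(\frac{\eps\,\|g\|}{|gx-y|}\Big)^p\|v\|_{p,x}\|w\|_{p,y}.
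\end{equation}

Cut $N$ at a dyadic shell of radius about $\eps^{-\eta}$. We choose $\eta>0$ so small that $\|n\|+|\log n|\leq C\eps^{-1/2}$ inside this shell. Outside, apply Lemma \ref{lem:shell} with $\hbar=\eps^2$. Since $\|v\|_a\leq C\eps^{-2a}\|v\|_{a,x}$, the outer contribution is bounded by any power of $\eps$ times suitable norms of $v$ and $w$.

Inside, write $n=\exp\eps X$. The map $N\times S\to\g'$ is a closed embedding, so $|nx-y|\geq c\min(1,|\eps X|+|x-y|)$. If $|\eps X|\leq1$, then $\|n\|$ is bounded, and (\ref{eq:pointwise}) bounds the integrand by any negative power of $1+|X|+|x-y|/\eps$. If $|\eps X|\geq1$, it bounds the integrand by any power of $\eps$. It remains to integrate over $|X|>R$.
\end{proof}

In particular, for $x\in S$ and $v,w\in\Vcal^x$,
\begin{equation}\label{eq:limitB}
\lim B_\eps(v_\eps,w_\eps)=\int_\n(\pi_0(X)v,w)\,dX .
\end{equation}

\subsection{Comparison with the Whittaker module}

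We now take $x=f$, so that $K_x=K$, and we write $\pi_\eps=\pi^f_\eps$. For a test function $\beta$ on $\n$ or on $\g'$, we put $\pi_\eps(\beta)=\int\beta(Y)\pi_\eps(Y)\,dY$.

\begin{lem}\label{lem:lift}
Let $v\in\pi^\infty$, and let $\beta\in C_c^\infty(\n)$ have integral $1$. The family $v_\eps=c_\eps^{-1}\pi_\eps(\beta)\pi(a_\eps)v$ belongs to $\Vcal^f$, and $q_\eps v_\eps=q(v)$.
\end{lem}

\begin{proof}
The last equality follows from the invariance of $q_\eps$. We have
$$
\|v_\eps\|^2=\int_Nb_\eps\big(\eps^{-1}\Ad(a_\eps)\log n\big)\,\psi(n)^{-1}(\pi(n)v,v)\,dn,
$$
where the convolution $b_\eps$ of $\beta^*$ and $\beta$ is bounded in $C_c^\infty(\n)$. The first factor vanishes on the shell of radius $r$ unless $r\leq C/\eps$. When we rescale this shell to radius one, the coordinate of degree $j$ is multiplied by $\eps^{j-1}r^j\leq Cr$. So Lemma \ref{lem:shell} applies with $\|\chi\|_{C^c}\leq Cr^c$. It bounds $\|v_\eps\|$, uniformly for $\beta$ and $v$ in bounded sets.

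To treat $D^f_Yv_\eps$, move $D^f_Y$ across $\pi_\eps(X)$ by (\ref{eq:conj}). We get a scalar and operators $D^f_{Y'}$, with coefficients polynomial in $(\eps,X)$. If $Y'\in\n$, an integration by parts transfers $D^f_{Y'}$ to $\beta$. If $Y'\in\g'_j$ with $j\leq1$, then $D^f_{Y'}\pi(a_\eps)v=\eps^{1-j}\pi(a_\eps)\,d\pi(Y')v$. So $D^f_Yv_\eps$ is a finite sum of vectors of the same form as $v_\eps$, with $\beta$ and $v$ in bounded sets. This is also true of the derivatives along $\kk$, and we conclude by induction.
\end{proof}

Let $\Fcal=L^2(\n^*)\otimes\varpi$ be the oscillator representation attached to $(\vv,\omega_f)$, on which $K$ acts by the Weil representation. We let $(\g')^f$ act trivially on $\Fcal$. By the Stone--von Neumann theorem,
$$
\Hcal^f=\Fcal\otimes\Kcal ,
$$
where $\Kcal$ is a unitary representation of $K$ and of the vector group $(\g')^f$.

\begin{prop}\label{prop:compare}
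If $\Kcal$ is $K$-admissible, then $W\simeq\Kcal$ as representations of $K$.
\end{prop}

\begin{proof}
Map $v\in\Vcal^f$ to the class of $(q_\eps v_\eps)$ in the ultrapower of $\wW$. By (\ref{eq:limitB}) and Lemma \ref{lem:eval} with $\ii=\n$, the closure of the image is isomorphic to $\varpi\otimes\Kcal$ as a representation of $K\ltimes U$. By Lemma \ref{lem:lift}, it contains the constant families, that is $\wW$. The families $(q_\eps v_\eps)$ are equicontinuous under $K\ltimes U$, so $EP_\tau$ acts on them term by term. We obtain inclusions
$$
EP_\tau\wW\ \subset\ EP_\tau(\varpi\otimes\Kcal)\ \subset\ \text{the ultrapower of }EP_\tau\wW .
$$
The middle space has finite dimension. So the first has too, and it is then equal to its ultrapower.
\end{proof}

\subsection{Continuous Whittaker functionals}

The next result is needed only for the second part of Theorem \ref{theo:main}.

\begin{prop}\label{prop:functional}
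Let $\ell$ be a continuous linear form on $\pi^\infty$ such that $\ell\circ\pi(n)=\psi(n)\ell$ for $n\in N$. Then $\ell$ vanishes on the kernel of $q$.
\end{prop}

\begin{proof}
Suppose that $q(v)=0$, and take $v_\eps$ as in Lemma \ref{lem:lift}. Put $\ell_\eps=c_\eps\,\ell\circ\pi(a_\eps)^{-1}$. For $\alpha\in C_c^\infty(\g')$, define $w_\eps$ by $(u,w_\eps)=\ell_\eps(\pi_\eps(\alpha)u)$. Derivatives $D^f_Y$ on either side of $\pi_\eps(\alpha)$ can be transferred to $\alpha$. Hence $\|w_\eps\|_{p,f}\leq C_p\,\eps^{-A}$, with $A$ independent of $p$.

We have $B_\eps(v_\eps,w_\eps)=0$. With $R=\eps^{-\eta}$ and $0<\eta<1$, Lemma \ref{lem:local} gives
\begin{equation}\label{eq:zero}
\int_{|X|\leq R}\ell_\eps\big(\pi_\eps(\alpha)\pi_\eps(X)v_\eps\big)\,dX\longrightarrow0 .
\end{equation}
Take $\eta$ so small that $\eps R^{3+\dim\n}\to0$. For $Y$ in the support of $\alpha$ and $X'$ in the support of $\beta$, the Campbell--Hausdorff formula gives
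$$
\pi_\eps(Y)\pi_\eps(X)\pi_\eps(X')=e^{i\varphi+O(\eps R^3)}\,\pi_\eps(X'')\,\pi_\eps(Y').
$$
Here $X''\in\n$, $Y'=Y_{\leq1}+O(\eps R^2)\in\g'_{\leq1}$, and $\varphi=\omega_f(Y,X+X')+\frac12\omega_f(Y_{\leq1},Y_{\geq2})$.

Conjugation by $a_\eps^{-1}$ turns $\pi_\eps(Y')$ into $\pi(\exp(Y_1+O(\eps R^2)))$. So the integrand of (\ref{eq:zero}) is
$$
\iint\alpha(Y)\beta(X')\,e^{i\varphi}\,\ell(\pi(\exp Y_1)v)\,dY\,dX'+O(\eps R^3).
$$
The main term is a Schwartz function of $X$. By Fourier inversion, its integral is a non-zero multiple of the integral of $\alpha(Y)\,\ell(\pi(\exp Y_1)v)$ over $\uu\oplus(\g')^f$, which is the $\omega_f$-orthogonal of $\n$. This integral therefore vanishes for every $\alpha$, and $\ell(v)=0$.
\end{proof}

\section{\Spinc\ quantization of the slice}

From now on $\pi=\pi'$, and $\Theta$ is its character.

\subsection{\Spinc\ prequantization}\label{sec:preq}

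Recall from \cite[Section 3.2]{Par19} that a \spinc\ bundle prequantizes a Hamiltonian manifold $(M,\Omega,\Phi)$ if its determinant line is a Kostant--Souriau line bundle for $(2\Omega,2\Phi)$. The orbit $\Ocal'$ carries such a bundle $\Scal_{\Ocal'}$. All spinor bundles are graded by the symplectic orientation.

The normal bundle of $M$ in $\Ocal'$ is $M\times\vv$, with the symplectic forms $\omega_m|_\vv$. The maps $\delta_\eps$ deform these forms to $\omega_f$. The action of $G$ on $\vv=(\n\oplus\n^*)\oplus\g'_1$ lifts to the metaplectic group, and $G$ acts properly on $M$. So $M\times\vv$ has an invariant metric and an equivariant spinor bundle $\Scal_\vv$ with trivial determinant. We define $\Scal_M$ by
$$
\Scal_{\Ocal'}|_M=\Scal_M\otimes\Scal_\vv .
$$
Then $\det\Scal_M=\det\Scal_{\Ocal'}|_M$, so $\Scal_M$ prequantizes $M$.

When $\Phi_G$ is proper, the integer $\QS(M\red\Ocal)$ is defined in \cite[Sections 3.4 and 5.2]{Par19}. It is the index of the induced Dirac operator on the orbifold $M\red\Ocal$ if $\Ocal$ is a regular value, and on a nearby generic reduced space otherwise. We sum over the components of $M$.

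\subsection{Local character formulas}

Let $s\in K$. For a real $K$-module $V$, let $V(s)$ be the subspace fixed by $s$. For small $X\in\kk(s)$, put
$$
A_s^V(X)=\det{}_{V(s)}\Big(\frac{e^{X/2}-e^{-X/2}}{X}\Big)^{-1/2}\det{}_{V/V(s)}\Big(\frac{1-se^X}{1-s}\Big)^{-1/2}.
$$
For $V=\g'$, this function is defined for small $X\in\g'(s)$.

Let $\Scal$ be a \spinc\ bundle on a symplectic manifold, and let $y$ be a fixed point of $s$. Choose an $s$-invariant compatible complex structure on the tangent space $T_y$, and write $\Scal_y=\bigwedge T_y\otimes L$. We put
$$
c_s(\Scal)(y)=\frac{s|_L}{\det_{\mathbb C}(1-s^{-1}\,|\,T_y/T_y(s))}.
$$
This is the locally constant function that occurs in the fixed point formula. It is multiplicative, so on $M^s$ we have
\begin{equation}\label{eq:mult}
c_s(\Scal_{\Ocal'})=c_s(\Scal_M)\,c_s(\Scal_\vv).
\end{equation}
We write $d\mathrm{vol}$ for the Liouville measure $\Omega^d/((2\pi)^d\,d!)$ in dimension $2d$.

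We need three formulas. The first is the character formula of Rossmann, Duflo--Heckman--Vergne and Bouaziz \cite{Ros,DHV,Bou} (see also \cite{DV}). For small $Z\in\g'(s)$,
\begin{equation}\label{eq:DHV}
\Theta(se^Z)=A_s^{\g'}(Z)\int_{(\Ocal')^s}c_s(\Scal_{\Ocal'})\,e^{i\langle\xi,Z\rangle}\,d\mathrm{vol}(\xi).
\end{equation}
The locally constant factor can be identified on a compact Cartan subgroup containing the image of $s$. There, Harish-Chandra's formula for $\Theta$ is the fixed point expression for $\Scal_{\Ocal'}$, and the components of $(\Ocal')^s$ contribute distinct exponentials by \cite{Ros}.

The second is Mehler's formula. Let $\mu(Y)\in\kk^*$ be the projection of $\frac12[Y,[Y,f]]$. For small $X\in\kk(s)$ and $Z\in\g'(s)$, with the exponential taken in the semidirect product of $K$ and the Heisenberg group,
\begin{equation}\label{eq:mehler}
\Tr\Fcal(s\exp(X+Z))=c_s(\Scal_\vv)\,A^\vv_s(X)\int_{\vv(s)}e^{i\langle\mu(Y),X\rangle+i\langle[Y,f],Z\rangle}\,d\mathrm{vol}(Y).
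\end{equation}
Both sides are distributions in $Z$ that depend smoothly on $X$, and it suffices to treat a complex line. If $s$ moves the line, the formula is a geometric series. If $s$ fixes it and $X$ has weight $t\neq0$, conjugation by the Heisenberg group reduces us to $Z=0$. The formula then reads $\sum_{k\geq0}e^{-i(k+1/2)t}=\frac{t/2}{\sin(t/2)}\cdot\frac1{it}$.

The third formula concerns the formal geometric quantization $\QSf_K(M)$ of \cite[Section 4.1]{Par19}, which is defined when $\Phi_K$ is proper.

\begin{prop}\label{prop:index}
Suppose that $\Phi_K$ is proper. Then $\QSf_K(M)$ is a distribution on $K$, and for small $X\in\kk(s)$,
$$
\QSf_K(M)(se^X)=\frac{A^{\g'}_s(X)}{A^\vv_s(X)}\int_{M^s}c_s(\Scal_M)\,e^{i\langle\Phi_K,X\rangle}\,d\mathrm{vol}.
$$
\end{prop}

\begin{proof}
The integral converges as a distribution by (\ref{eq:growth}). The semialgebraic function $|\Phi_K|^2$ has finitely many critical values. So the Kirwan vector field $\kappa(m)=-\Phi_K(m)\cdot m$ has a compact zero set. By definition, $\QSf_K(M)$ is then the index of one transversally elliptic symbol, the Clifford multiplication by $\nu-\kappa(m)$.

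We apply the index formula of Paradan and Vergne \cite{PV}. It integrates over $T^*M^s$ the Chern character of the symbol, cut off by means of the Liouville form. Here the Chern character is the product of a Thom form carried by the graph of $\kappa$ with characteristic forms of the base. On this graph the Liouville form of \cite{PV} restricts to $\theta=-(\kappa,\cdot)$. Integration over the fibers gives
\begin{equation}\label{eq:PV}
\QSf_K(M)(se^X)=\int_{M^s}c_s(\Scal_M)\,\widehat A_s(X)\,\mathrm{ch}(X)\,\Par(X).
\end{equation}
The terms are as follows. The form $\widehat A_s$ is the equivariant characteristic form of $TM|_{M^s}$ defined by the function $A_s$, and
$$
\mathrm{ch}(X)=(-2i\pi)^{-\dim M^s/2}\,e^{i(\langle\Phi_K,X\rangle-\Omega)}.
$$
With $D$ the equivariant differential, and $\chi$ an invariant compactly supported function equal to $1$ near the zeros of $\kappa$,
$$
\Par=\chi+d\chi\wedge\gamma,\qquad\gamma=-i\theta\int_0^\infty e^{itD\theta}\,dt .
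$$

The direct sum of $TM$, $M\times\vv$ and a bundle with trivial action is equivariantly isomorphic to $M\times\g'$. Indeed, the bundle of stabilizers on the regular orbit $\Ocal'$ is equivariantly trivial. Since $\Par$ is closed and compactly supported, we may replace $\widehat A_s$ by the function $A^{\g'}_s/A_s^\vv$ in (\ref{eq:PV}).

It remains to replace $\Par$ by $1$. We have $1-\Par=D((1-\chi)\gamma)$. Write $D\theta(X)=d\theta+\langle\Phi_\theta,X\rangle$. Then $(\Phi_\theta,\Phi_K)=|\kappa|^2$, and so
$$
|\Phi_K+t\Phi_\theta|\geq|\Phi_K|+t\,|\kappa|^2/|\Phi_K| .
$$
Pair $\mathrm{ch}(X)\gamma(X)$ with a test function $\varphi(X)$. We obtain a sum of terms $\int_0^\infty t^a\,\widehat\varphi(\Phi_K+t\Phi_\theta)\,dt$, multiplied by forms of polynomial growth. Outside a compact set, $1/|\kappa|$ is polynomially bounded. By (\ref{eq:growth}), the resulting form is rapidly decreasing on $M^s$. Stokes' theorem therefore applies, and $1-\Par$ contributes zero.
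\end{proof}

\subsection{Restriction to the maximal compact subgroup}

\begin{theo}\label{theo:K}
If $\Phi_K$ is proper, then $W$ is $K$-admissible and $W|_K=\QSf_K(M)$.
\end{theo}

For $\beta\in C_c^\infty(K\times\g')$, put $\pi_\eps(\beta)=\int\beta(k,Y)\,\pi(k)\pi_\eps(Y)\,dk\,dY$. We define two distributions on $K\times\g'$ by
$$
T_\eps(\beta)=\Tr\pi_\eps(\beta),\qquad T_0(k,Y)=\QSf_K(M)(k)\,\Tr\big(\Fcal(k)\Fcal(Y)\big).
$$
The last product makes sense, because its second factor is smooth in $k$ as a tempered distribution in $Y$.

\begin{prop}\label{prop:limit}
If $\Phi_K$ is proper, then $T_\eps\to T_0$ as $\eps\to0$.
\end{prop}

\begin{proof}
\emph{Descent.} Represent the group $K\ltimes(G'\times\Rbb)$ by $(k,g,c)\mapsto e^{ic}\pi(k)\pi(g)$. We use on it the local coordinates
$$
(k,Y,c)\mapsto(k,\ \exp\eps Y,\ c-\langle f,Y\rangle/\eps).
$$
By (\ref{eq:bch}), the group law in these coordinates extends analytically to $\eps=0$. There it is the law of the semidirect product of $K$ with the Heisenberg group. For each $\eps\geq0$, the distribution $e^{ic}T_\eps$ is invariant under conjugation.

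Fix $s\in K$. Consider the slice formed by the elements $s\exp(X+Z+c)$, with $X\in\kk(s)$ small, $Z\in\g'(s)$ and $c\in\Rbb$. Conjugate it by $\exp V_1\exp V_2$, where $V_1\in(1-s)\kk$ is small and $V_2\in(1-s)\g'$. For $\eps=0$ this gives a diffeomorphism onto the product of a neighborhood of $s$ with $\g'\times\Rbb$, because $1-se^X$ is invertible on $(1-s)\g'$. The map depends smoothly on $\eps$. So it suffices to prove that the restrictions of $T_\eps$ to the slice converge to that of $T_0$.

The restriction of $T_\eps$ is $e^{-i\langle f,Z\rangle/\eps}\,\Theta(se^{X+\eps Z})$. By (\ref{eq:DHV}), its value on a test function $\varphi(X,Z)$ is
\begin{equation}\label{eq:orbit}
\int_{(\Ocal')^s}c_s(\Scal_{\Ocal'})\ \widehat{\varphi_\eps}\big(\xi|_\kk,\zeta\big)\,d\mathrm{vol}(\xi),\qquad\zeta=\eps\xi-f/\eps .
\end{equation}
Here $\varphi_\eps=\varphi\cdot A_s^{\g'}(X+\eps Z)$ converges in $C_c^\infty$ to $\varphi\cdot A_s^{\g'}(X)$.

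\emph{Coordinates near $f$.} The Liouville measure is tempered. So, for any $\eta>0$, the region $|\eps^2\xi-f|\geq\eta$ contributes $O(\eps^\infty)$ to (\ref{eq:orbit}). The map $(Y,y)\mapsto e^Yy$ is a local diffeomorphism from $\vv(s)\times S^s$ to $\g'(s)$ at $(0,f)$. For small $\eta$, we can therefore write, in the remaining region,
$$
\xi=e^{\eps Y}a_\eps\, m,\qquad \eps^2\xi=e^{\eps Y}\delta_\eps(m),\qquad Y\in\vv(s),\quad m\in M^s .
$$
The points $\xi$ and $m$ lie in the same component of $(\Ocal')^s$, and
$$
|\zeta|\asymp|Y|+|\delta_\eps(m)-f|/\eps .
$$
Since $[Y,f]$ is orthogonal to $\kk$, we have $(e^Yy-y)|_\kk=O(|Y|^2+|Y|\,|y-f|)$ near $(0,f)$. Also $\delta_\eps(m)|_\kk=\eps^2\Phi_K(m)$. Hence
\begin{equation}\label{eq:dom}
|Y|\leq C|\zeta|,\qquad|\Phi_K(m)|\leq\big|\,\xi|_\kk\big|+C|\zeta|^2 .
\end{equation}
For fixed $(Y,m)$, we have $\zeta\to[Y,f]$ and $\xi|_\kk\to\Phi_K(m)+\mu(Y)$.

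In these coordinates the symplectic form is the sum of the form of $M^s$ and of $\pm\, d\langle a_\eps m,\,e^{-\eps Y}de^{\eps Y}\rangle$. As $a_\eps m=\eps^{-2}f+\sum_{j\geq0}\eps^jz_j$, this second term is the symplectic form of $\vv(s)$, up to an error bounded by $\eps$ times a polynomial in $|Y|$ and $|m|$.

\emph{The limit.} By (\ref{eq:dom}) and (\ref{eq:growth}), the integrand of (\ref{eq:orbit}) is rapidly decreasing in $(Y,m)$, uniformly in $\eps$. By dominated convergence, the restriction of $T_\eps$ tends to
$$
A_s^{\g'}(X)\int_{M^s}c_s(\Scal_{\Ocal'})\,e^{i\langle\Phi_K,X\rangle}d\mathrm{vol}\ \cdot\int_{\vv(s)}e^{i\langle\mu(Y),X\rangle+i\langle[Y,f],Z\rangle}d\mathrm{vol}(Y).
$$
By (\ref{eq:mult}), (\ref{eq:mehler}) and Proposition \ref{prop:index}, this is the restriction of $T_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:K}]
Let $\beta\in C_c^\infty(K\times\g')$ and $b_\eps=\pi_\eps(\beta)^*\pi_\eps(\beta)$. The operators $b_\eps$ and $b_\eps^2$ are given by test functions, which converge to the twisted convolutions $\beta^*\beta$ and $(\beta^*\beta)^2$. By Proposition \ref{prop:limit} and the Banach--Steinhaus theorem, $\Tr b_\eps$ is bounded and $\Tr b_\eps^2\to T_0((\beta^*\beta)^2)$.

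Integration by parts shows that $\pi_\eps(\beta)$ and its adjoint send bounded families into $\Vcal^f$. So the ultraproduct of the $b_\eps$ is $\pi_0(\beta^*\beta)$ on $\Hcal^f$, and zero on the orthogonal complement. The $j$-th eigenvalue of $b_\eps$ is at most $C/j$. Thus $b_\eps$ is uniformly approximated, in Hilbert--Schmidt norm, by operators of bounded rank, and we obtain
\begin{equation}\label{eq:schatten}
\Tr\pi_0\big((\beta^*\beta)^2\big)=T_0\big((\beta^*\beta)^2\big).
\end{equation}
The left side is the fourth power of the Schatten $4$-norm of $\pi_0(\beta)$, and $T_0$ is tempered in $Y$. So (\ref{eq:schatten}) extends by continuity to Schwartz functions.

Take for $\beta$ the product of three functions: the one that defines $P_\tau$, the Gaussian on $\vv$ that projects $\Fcal$ onto its vacuum line $L_0$, and a $K$-invariant Gaussian of integral $1$ on $(\g')^f$. The right side of (\ref{eq:schatten}) is then $\dim\tau$ times the multiplicity of $\tau$ in $L_0\otimes\QSf_K(M)$. As the last Gaussian concentrates at the origin, the left side increases to the dimension of the $\tau$-component of $L_0\otimes\Kcal$. Hence $\Kcal|_K=\QSf_K(M)$, and Proposition \ref{prop:compare} concludes the proof.
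\end{proof}

\section{Multiplicities of the Whittaker module}

For semisimple $G$ we use three results of \cite{Par19}. Let $\Scal_{\mathfrak p}$ be the difference of the two half-spinor modules of $\g/\kk$.
\begin{itemize}
\item[(P1)] A formal sum $V$ of discrete series with finite coefficients has finite $K$-multiplicities, and it is determined by $V|_K\otimes\Scal_{\mathfrak p}$ \cite[Proposition 2.8]{Par19}.
\item[(P2)] If a Hamiltonian action of $G$ and its moment map $\Phi_G$ are both proper, then $\Phi_K$ is proper. If the manifold is not empty, $G$ and $K$ have the same rank \cite[Proposition 5.1]{Par19}.
\item[(P3)] Suppose moreover that the manifold $M$ is \spinc-prequantized and has abelian infinitesimal stabilizers. Then $V=\sum_\Ocal\QS(M\red\Ocal)\,\pi^G_\Ocal$ satisfies $V|_K\otimes\Scal_{\mathfrak p}=\QSf_K(M)\otimes\Scal_{\mathfrak p}$ \cite[Corollary 5.8]{Par19}.
\end{itemize}

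\subsection{Admissibility}\label{sec:adm}

\begin{lem}\label{lem:cone}
If $\Phi_K$ is not proper, then $\As(\Ocal')\cap S\cap\kk^\perp$ contains a point $x\neq f$.
\end{lem}

\begin{proof}
Let $m_j\to\infty$ in $M$, with $\Phi_K(m_j)$ bounded. Choose $\eps_j\to0$ such that $|\delta_{\eps_j}(m_j)-f|=1$. The point $\delta_{\eps_j}(m_j)$ belongs to $\eps_j^2\Ocal'\cap S$, and its projection to $\kk^*$ tends to zero. Any limit point is suitable.
\end{proof}

\begin{lem}\label{lem:infinite}
Let $x\in S\cap\kk^\perp$ with $x\neq f$. If $\Hcal^x\neq0$, then $W$ is not $K$-admissible.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be a $K_x$-stable complement of $\kk_x$ in $\kk$, of dimension $d$, and put $\ii=\n\oplus\mathfrak m$. Since $x$ vanishes on $\kk$ and agrees with $f$ on $\uu$, we have $\omega_x(\ii,\ii+\g'_1)=0$. Since $[\kk,x]\subset(\g')^e$ and $\g'=(\g')^e\oplus[\vv,x]$, the space $\ii$ meets the kernel of $\omega_x$ trivially.

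By Lemma \ref{lem:eval}, the form $b(v,w)=\int_\ii(\pi_0(Y)v,w)\,dY$ on $\Vcal^x$ is non-negative and non-zero. It is invariant under $K_x$ and under the Heisenberg group of $\g'_1$. So $E$ is non-zero on its completion. Every representation of $K_x$ occurs in some representation of $K$. We can thus find $\tau\in\widehat K$, with character $\chi_\tau$, and $v\in\Vcal^x$ such that $v'=Ev$ satisfies
\begin{equation}\label{eq:positive}
\int_{K_x}\overline{\chi_\tau(k)}\;b(\pi_0(k)v',v')\,dk>0 .
\end{equation}

We have
$$
\|EP_\tau\,q_\eps v_\eps\|^2=\dim\tau\int_K\overline{\chi_\tau(k)}\,B_\eps(\pi(k)v'_\eps,v'_\eps)\,dk .
$$
Lemma \ref{lem:local}, applied to the points $kx$ and $x$, bounds the integrand by any negative power of $1+|kx-x|/\eps$. Near $K_x$, write $k=e^{\eps Z}k_0$ with $Z\in\mathfrak m$ and $k_0\in K_x$, and note that $\pi(e^{\eps Z})=\pi^x_\eps(Z)$. By (\ref{eq:limitB}), the limit of $\eps^{-d}\|EP_\tau\,q_\eps v_\eps\|^2$ is a positive multiple of (\ref{eq:positive}).

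On the other hand, let $u\in\pi^\infty$. By Lemma \ref{lem:lift}, $EP_\tau\,q(u)=q_\eps u_\eps$ for a family $(u_\eps)\in\Vcal^f$. Since $x\neq f$, Lemma \ref{lem:local} gives
$$
(EP_\tau\,q_\eps v_\eps,\,q(u))=B_\eps(v_\eps,u_\eps)=O(\eps^\infty).
$$
If $EP_\tau\wW$ had finite dimension, this would imply $\|EP_\tau\,q_\eps v_\eps\|=O(\eps^\infty)$, a contradiction.
\end{proof}

\begin{lem}\label{lem:nonzero}
If $x\in\As(\Ocal')$, then $\Hcal^x\neq0$.
\end{lem}

\begin{proof}
The element $x$ is nilpotent. We argue by descending induction on $\dim G'x$. Choose a triple with third element $x$ that is centralized by the compact group $K_x$. Let $S_x$ and $W_x$ be its slice and its Whittaker module. By Lemma \ref{lem:lift} and (\ref{eq:limitB}), it suffices to show that $W_x\neq0$. For this we apply the previous results to the trivial group.

The open set $G'S_x$ contains $x$, so it meets $t\Ocal'$ for some $t>0$. Using the dilations of $S_x$, we see that $\Ocal'\cap S_x$ is not empty. If it is compact, Theorem \ref{theo:K} and Proposition \ref{prop:index} show that $\dim W_x$ is its volume, which is positive.

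Otherwise, Lemma \ref{lem:cone} gives a point $y\neq x$ of $\As(\Ocal')\cap S_x$. The nilpotent orbit $G'y$ is stable under the dilations, so its closure contains $x$. It differs from $G'x$, which meets $S_x$ only at $x$. Hence $\dim G'y>\dim G'x$, and $\Hcal^y\neq0$ by induction. By Lemma \ref{lem:infinite}, $W_x$ has infinite dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:adm}]
A $K$-admissible unitary representation is $G$-admissible \cite{Kob}. Conversely, if $W$ is $G$-admissible, it is a sum of discrete series by Lemma \ref{lem:tempered}, and it is $K$-admissible by (P1). Also $\Phi_G$ is proper if and only if $\Phi_K$ is, by (P2) and because $\Phi_K$ factors through $\Phi_G$. So we may replace $G$ by $K$ in conditions 1 and 2.

Now 3 implies 2 by Lemma \ref{lem:cone}, and 2 implies 1 by Theorem \ref{theo:K}. Finally, 1 implies 3 by Lemmas \ref{lem:infinite} and \ref{lem:nonzero}.
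\end{proof}

\begin{exam}[Bessel models]
Let $G'=Sp(2n,\Rbb)$, let $f$ be a definite element for the Siegel parabolic subgroup, and let $G=SO(n)$. Up to sign, the slice consists of the matrices $\left(\begin{smallmatrix}A&C\\ I&A\end{smallmatrix}\right)$ with $A$ antisymmetric and $C$ symmetric, and $\Phi_G$ is proportional to $A$. If $A=0$, the square of the matrix is $\mathrm{diag}(C,C)$, which is nilpotent only for $C=0$. So condition 3 holds, and Theorem \ref{theo:main} applies to every discrete series of $G'$.
\end{exam}

\begin{exam}[Fourier--Jacobi models]
Let $G'=Sp(2n,\Rbb)$ with $n\geq2$, and view $\g'$ as the space of quadratic forms in $(x,p,y)\in\Rbb\times\Rbb\times\Rbb^{2n-2}$. Take $f=\pm x^2$, and let $G$ be the metaplectic cover of $Sp(2n-2,\Rbb)$. The slice consists of the forms $f+F(p,y)$. If $\pi'$ is holomorphic, the elements of $\As(\Ocal')$ are semidefinite. A semidefinite form in $S\cap\kk^\perp$ is equal to $f+cp^2$, and it is nilpotent only for $c=0$. So condition 3 holds.
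\end{exam}

\subsection{Proof of the main theorem}

Suppose that $W$ is admissible. By Theorem \ref{theo:adm} and (P2), the maps $\Phi_G$ and $\Phi_K$ are proper. By Theorem \ref{theo:K},
$$
W|_K=\QSf_K(M).
$$
If $M$ is empty, then $W=0$ and (\ref{eq:main}) holds.

If $G=K$ is compact, we use the theorem of Hochs and Song \cite{HS}, in the form \cite[Theorem 4.6]{Par19}. For a proper moment map and abelian infinitesimal stabilizers, it states that $\QSf_K(M)=\sum_\Ocal\QS(M\red\Ocal)\,\pi^K_\Ocal$. This is (\ref{eq:main}).

Suppose that $G$ is semisimple. By Lemma \ref{lem:tempered}, $W$ is a sum of discrete series. Let $V$ be the right side of (\ref{eq:main}). By Sections \ref{sec:slices} and \ref{sec:preq}, we can apply (P3) to each component of $M$. We obtain
$$
V|_K\otimes\Scal_{\mathfrak p}=\QSf_K(M)\otimes\Scal_{\mathfrak p}=W|_K\otimes\Scal_{\mathfrak p}.
$$
Hence $W=V$ by (P1).

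We turn to the second assertion. The map $T_0\mapsto(1\otimes T_0)\circ q$ embeds $\Hom_G(W,\pi^G_\Ocal)$ in the space of continuous equivariant maps $T:\pi^\infty\to\varpi\otimes\pi^G_\Ocal$. We show that it is onto.

By Proposition \ref{prop:functional}, such a map $T$ factors through $q(\pi^\infty)$. This subspace of $\wW$ is dense and stable under $EP_\tau$. So it contains the finite-dimensional spaces $EP_\tau\wW$. Thus $T(\mathbf 1\otimes w)=\mathbf 1\otimes T_0w$, for a $K$-map $T_0$ defined on the $K$-finite vectors of $W$.

An element $X\in\g$ acts on $\varpi$ as a quadratic element of the enveloping algebra of $\uu$. So $1\otimes X$ is given by an element of the enveloping algebra of $\g\ltimes\uu$, and $T_0$ commutes with $\g$. Since $W$ is admissible, $T_0$ extends to an element of $\Hom_G(W,\pi^G_\Ocal)$. The image of $T-(1\otimes T_0)\circ q$ is stable under $U$ and is annihilated by every $EP_\tau$. It is therefore zero. This completes the proof of Theorem \ref{theo:main}. \qed

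\begin{proof}[Proof of Corollary \ref{coro:jacobi}]
The complexified centralizer of $h$ has a dense orbit through $f$ in the complexification of $\g'_{-2}$. For a real point $\xi$ of this orbit, the linear equation $[e_\xi,\xi]=h$ has a unique solution of degree $2$, which is therefore real. The group $G$ centralizes the resulting triple.

The group $N$ is central in $G\ltimes U$. Since $\pi'\subset L^2(G')$, the spectral measure of $\pi'|_N$ is absolutely continuous. The estimates of Lemma \ref{lem:shell} are locally uniform in $\xi$. So the forms $B_\xi(v,w)$ are, up to a constant, the densities of the spectral measures of the smooth vectors. Hence $v\mapsto(q_\xi v)_\xi$ extends to an isometry of $\pi'$ into $\int^\oplus\varpi_\xi\otimes W_\xi\,d\xi$. Its image is stable under $N$ and total in the fibers, so it is onto. It remains to apply Theorems \ref{theo:adm} and \ref{theo:main} to each $W_\xi$.
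\end{proof}

\end{document}
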